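\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\act}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
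\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Lefschetz hyperplane theorem for Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the extended Fukaya categories of a Fano manifold and of a Fano hyperplane section agree up to a Clifford algebra, away from a single eigenvalue of the first Chern class. More generally, a smooth log Fano divisor determines, together with one Laurent polynomial, the part of the ambient Fukaya category on which its class is invertible.
\end{abstract}

\maketitle

\section{Introduction}

The circle bundle construction of Biran and Cieliebak \cite{BC,Bi} produces Lagrangians in a symplectic manifold $X$ from Lagrangians in a divisor $D\subset X$. If $p:S\to D$ is the boundary of a standard tubular neighborhood, then the \emph{lift} of $L\subset D$ is $p^{-1}(L)$. This is the geometric composition of $L$ with the Lagrangian correspondence
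\begin{equation}\label{Lambda}
\Lambda=\{(p(x),x)\,|\,x\in S\}\subset D^-\times X ,
\end{equation}
where $D$ carries the reduced symplectic form. The composition is embedded. In monotone settings, the theorem of Wehrheim and Woodward \cite{WW} therefore allows one to replace the lift by the sequence $(L,\Lambda)$ in any Floer cohomology group. Such sequences are the objects of the \emph{extended Fukaya category} of Ma'u, Wehrheim and Woodward \cite{MWW}, which contains the usual monotone Fukaya category as a full subcategory. We write $\Fuk(X)_\lambda$ for the extended category, over $\C$, of objects with disk invariant $\lambda$. It vanishes unless $\lambda$ is an eigenvalue of quantum multiplication by $c_1(X)$.

Several invariants of $D$ and $X$ have been compared by means of this construction. Biran and Khanevsky \cite{BK} found a Gysin sequence for the self-Floer cohomology of a lift. Perutz \cite{Pe} proved a Gysin sequence for spherically fibered correspondences and conjectured a refinement to $A_\infty$ modules. Disk potentials of lifts are computed in \cite{open}, spectral invariants are compared by Kawamoto \cite{Ka}, and relative symplectic cohomology is studied by Jo and Kang \cite{JK}. For closed strings there is the quantum Lefschetz principle \cite{CG}. Golyshev, Galkin and Przyjalkowski observed that it matches the nonzero quantum eigenvalues of $X$ and $D$; see \cite[Proposition~1.10]{GLLX}, which reports on work of Galkin and Iritani.

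These results leave open how much of one Fukaya category is determined by the other. Our answer is that, with the exception of one eigenvalue on each side, the two categories are the same up to a Clifford factor. Let $\Cl_j$ be the complex Clifford algebra on $j$ odd generators. For a $\Z_2$-graded $A_\infty$ category $\cA$, let $\cA^\Z$ be the $\Z$-graded category over $\C$ with morphism spaces $\hom^k=\hom^{k\bmod 2}$. A \emph{Morita equivalence} is a quasi-equivalence between the split closures of the categories of twisted complexes. Every Fano manifold is given a K\"ahler form in the class $c_1$.

\begin{theorem}\label{main}
Let $X$ be a Fano manifold of complex dimension $n\ge2$ with $c_1(X)=NH$ for an integral class $H$. Let $D\subset X$ be a smooth divisor in the class $dH$, where $0<d<N$ are integers, and put $r=N-d$. There is an integer $a$, equal to zero unless $r=1$, with the following property. Whenever $\lambda\ne0$ and
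\begin{equation}\label{eigen}
\Bigl(\frac{\mu+a}{r}\Bigr)^{r}=d^d\Bigl(\frac{\lambda}{N}\Bigr)^{N},
\end{equation}
there is for each $j\geq 0$ a Morita equivalence
\begin{equation}\label{equiv}
\bigl(\Fuk(D)_\mu\otimes\Cl_{j+1}\bigr)^\Z\;\simeq\;\bigl(\Fuk(X)_\lambda\otimes\Cl_j\bigr)^\Z .
\end{equation}
Up to shift, it takes each object $L$ to its lift, equipped with a suitable line bundle.
\end{theorem}

Every $\lambda\neq0$ and every $\mu\neq-a$ occurs in \eqref{eigen}. We do not assume that quantum cohomology is semisimple, that either category is smooth, or that any generation criterion holds. The exceptional eigenvalue has to be omitted: $\Fuk(\CP^n)_0$ vanishes, while for $n\ge3$ a quadric in $\CP^n$ contains a Lagrangian sphere that is a nonzero object with $\mu=0$. We pass to $\Z$-gradings because our equivalence rescales the two-periodicity.

We deduce Theorem~\ref{main} from a result in which $D$ need not be ample. Let $h\in H^2(D)$ be the first Chern class of its normal bundle. Twisting by the $B$-field $z^{-h}$ gives a family of Fukaya categories of $D$ parametrized by $z\in\C^*$. The disks of Maslov index two on $\Lambda$ give a Laurent polynomial $W(z)$. From these data we form a category $\MF(D,W-\lambda)_{z_0}$. Its objects are branes $L$ in $D$ defined over the formal neighborhood of $z_0$, each coupled to the Koszul matrix factorization of $\lambda-W(z)-w(L)$, where $w(L)$ is the disk invariant; see Definition~\ref{defMF}. On the other side, let $\Fuk(X)_{\lambda,z_0}$ be the summand of the split closure of $\Fuk(X)_\lambda$ on which the class $[D]\in QH(X)$ has generalized eigenvalue $z_0$.

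\begin{theorem}\label{general}
Let $X$ be a Fano manifold of complex dimension $n\geq2$, and let $D\subset X$ be a smooth connected divisor such that $-K_X-D$ is ample. For all $\lambda\in\C$ and $z_0\in\C^*$, the transpose of $\Lambda$ induces a Morita equivalence of $\Z_2$-graded categories
$$
\Fuk(X)_{\lambda,z_0}\;\simeq\;\MF(D,W-\lambda)_{z_0}.
$$
\end{theorem}

The functor is a relative version of the localized mirror functor of Cho, Hong and Lau \cite{CHL}, with a circle bundle over $D$ in place of a Lagrangian torus. For a monotone torus, J.~Smith \cite{Sm} showed that isolated critical points of the potential give summands of quantum cohomology and of the Fukaya category. The step from Theorem~\ref{general} to Theorem~\ref{main} is a form of Kn\"orrer's argument \cite{Kn}.

The proof consists in computing the two compositions of $\Lambda$ with its transpose. In Theorem~\ref{triangles} we obtain
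\begin{equation}\label{cones}
(\Lambda,\Lambda^t)\cong\Cone\bigl(h-zW'(z):\Delta_D\to\Delta_D\bigr),\qquad
(\Lambda^t,\Lambda)\cong\Cone\bigl([D]-z:\Delta_X\to\Delta_X\bigr).
\end{equation}
The first is a Gysin sequence, and the action filtration that we use for it follows Seidel \cite{Se} and Perutz \cite{Pe}. The second has the shape of the triangle for a fibered Dehn twist \cite{WWtri,MW}. It is what forces \emph{every} object of $\Fuk(X)_{\lambda,z_0}$ to come from $D$, and for this it is essential to know the map between the diagonals. The main new ingredient is a residue formula, which determines the kernel of the closed-open map $QH(X)\to HF(\Lambda,\Lambda)$ when $z$ is allowed to vary. Its geometric input is that the only disks of Maslov index two on $\Lambda$ that meet $D$ are the fibers of the tubular neighborhood. By duality the cones are then direct summands of the compositions. The complementary summand on $D$ vanishes by the action filtration, and the one on $X$ by a count of lengths.

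We mention three consequences of Theorem~\ref{main}. First, lifting tensors all Floer cohomology groups in $\Fuk(D)_\mu$ with $\Cl_1$, compatibly with products. Second, a collection of objects split-generates $\Fuk(D)_\mu$ if and only if its lifts split-generate $\Fuk(X)_\lambda$; see Corollary~\ref{generation}. Third, the theorem can be iterated. Let $X\supset D_1\supset\dots\supset D_k$ be a chain of smooth divisors in multiples of $H$, with $k<n$ and total degree less than $N$. Then for all $\mu$ but one, $(\Fuk(D_k)_\mu\otimes\Cl_k)^\Z$ is Morita equivalent to $\Fuk(X)_\lambda^\Z$ for some $\lambda\ne0$. In this sense everything new in the Fukaya category of a Fano complete intersection lies at one eigenvalue, as everything new in its cohomology lies in the middle degree.

\section{Fukaya categories and the circle bundle correspondence}

We begin by listing the properties of quilted Floer theory on which we rely. We then construct $\Lambda$, and reduce both theorems to the exact triangles \eqref{cones}, which are established in Section~\ref{sec:tri}.

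\subsection{Monotonicity assumptions and quilted setup}\label{sec:setup}

The coefficient ring is either $\C$ or $\cO=\C[[t]]$. We write $\K=\C((t))$, and a subscript $0$ on a brane or functor denotes reduction modulo $t$.

All symplectic manifolds are closed and simply connected, and satisfy $[\omega]=c_1$. Each carries a \emph{$B$-field}, that is, a closed two-form $b$ with coefficients in our ring. A \emph{correspondence} from $M_0$ to $M_1$ is a closed connected oriented Lagrangian $L\subset M_0^-\times M_1$ for which the Maslov index of a disk is twice its area. It is equipped with a spin structure\footnote{This is the convention of \cite{Fu}. It makes the diagonal a unit without any shift of background classes.} on $TL\oplus TM_0$, and with a line bundle with connection whose curvature cancels $(b_1-b_0)|_L$. A quilted map $u$ is counted with the homotopy invariant weight $\wt(u)$, the product of $\exp\int u^*b$ and the holonomies along the seams. Let $n_\beta$ be the signed number of pseudoholomorphic disks through a generic point of $L$ in a class $\beta$ of Maslov index two. The \emph{disk invariant} is
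$$
w(L)=\sum\nolimits_\beta n_\beta\wt(\beta).
$$

A \emph{generalized correspondence} is a finite composable sequence of correspondences, with arbitrary $B$-fields on the intermediate manifolds. Its disk invariant is the sum of those of its terms, and changes sign under transposition. The empty sequence is written $\Delta$. A \emph{brane} in $M$ is a generalized correspondence from a point to $M$. In Theorem~\ref{main}, the $B$-fields on $X$ and $D$ themselves are zero.

These assumptions imply an area-index relation. Give each $\det TM$ a unitary connection with Chern form $\omega$. Along a correspondence $L$ the orientation trivializes the determinant line, and the connection form is closed. It is exact by monotonicity, since every loop in $L$ bounds a disk. Write $\area(u)=\int u^*\omega$. By Stokes' theorem, on a given quilted surface $\Ind(u)-2\area(u)$ is a constant plus a sum of contributions from the limits of $u$. For polygons with inputs $x_1,\dots,x_k$ and output $x_0$ this reads
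\begin{equation}\label{areaindex}
\area(u)=\tfrac12\Ind(u)+\act(x_1)+\dots+\act(x_k)-\act(x_0),
\end{equation}
where $\act$ is a real function on the generators.

We use the following results from \cite{WWq,WWf,MWW}, with orientations as in \cite{WWo,Fu} and with Maslov index two disks treated as in \cite{Oh,WWt,Sh}.\footnote{Our standing assumptions differ from those of \cite{MWW} in three respects. The condition on fundamental groups there serves to give the area-index relation, which we have just checked. The weights are locally constant and multiplicative under gluing, so they do not affect any argument with moduli spaces. Finally, a disk bubble lowers the index by at least two. In moduli spaces of dimension at most one it can therefore only be attached to a constant Floer trajectory, and this produces the formula for $\m_1^2$.} We write $\hom$ for morphism complexes and $\Hom$ for their cohomology. Morphisms may have either parity, and isomorphisms and adjunctions are understood up to shift.

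\begin{enumerate}
\item[(Q1)] The generalized correspondences from $M_0$ to $M_1$ with disk invariant $c$ form a $\Z_2$-graded, cohomologically unital $A_\infty$ category $\Fuk(M_0,M_1)_c$, whose morphism complexes are free of finite rank. We put $\Fuk(M)_c=\Fuk({\rm pt},M)_c$. The operations $\m_k$ are also defined for objects with different disk invariants. They satisfy the same relations, except that $\m_1^2=\pm(w(L')-w(L))$ on $\hom(L,L')$.

\item[(Q2)] Concatenation defines an $A_\infty$ functor from $\Fuk(M_0,M_1)_{c'}$ to the category of $A_\infty$ functors $\Fuk(M_0)_c\to\Fuk(M_1)_{c+c'}$. In particular, an exact triangle of correspondences can be evaluated on a brane.

\item[(Q3)] The group $\Hom(L,L')$ depends only on the cyclic sequence formed by $L$ and the transpose of $L'$. So for a correspondence $L$, and $P=(L,L^t)$ or $(L^t,L)$, both $\Hom(\Delta,P)$ and $\Hom(P,\Delta)$ are identified with $HF(L,L)$. The morphisms $\eta:\Delta\to P$ and $\eps:P\to\Delta$ given by the identity $1_L$ are the units and counits of adjunctions between $L$ and $L^t$.

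\item[(Q4)] The ring $\Hom(\Delta_M,\Delta_M)$ is the quantum cohomology $QH(M)$, with spheres weighted by $\exp\int b$. It acts by incidence conditions in a patch labeled $M$. The action is central and compatible with (Q2) and (Q3). The pairing $(y,x)\mapsto\int_M y\circ x$ of $\Hom(P,\Delta_M)$ with $\Hom(\Delta_M,P)$ is induced by a perfect pairing of complexes.
\end{enumerate}

For $\kappa\in H^2(M_0\times M_1,L;\C)$, the image of $\kappa$ in $H^2(M_0)\oplus H^2(M_1)$ acts on $L$ as the scalar
\begin{equation}\label{divisor}
f_\kappa=\sum\nolimits_\beta n_\beta\,\kappa(\beta)\wt(\beta).
\end{equation}
For the Maslov class this is the formula of Auroux, Kontsevich and Seidel \cite[Lemma~2.7]{Sh}. The proof applies to any cycle disjoint from $L$, and we recall it in Step~1 of Proposition~\ref{residue}. We apply \eqref{divisor} to each term of a brane $L$ in $M$ and add up; the classes on the intermediate manifolds cancel. Taking for $\kappa$ half the Maslov class, or the derivative of $\log\wt$ at $t=0$, we find
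\begin{equation}\label{acts}
c_1(M)\text{ acts on $L$ as }w(L),\qquad
\tfrac{d}{dt}\big|_{0}[b]\text{ acts on $L_0$ as }\tfrac{d}{dt}\big|_{0}w(L).
\end{equation}

\subsection{The correspondence and its disks}\label{sec:disks}

From now on $(X,D)$ is as in Theorem~\ref{general}. By adjunction $D$ is Fano, so both manifolds are simply connected. Let $p:\cN\to D$ be the holomorphic normal bundle.

\begin{lemma}[Monotone neighborhood]\label{tube}
There is a K\"ahler form on $\cN$, invariant under rotation of the fibers, with an invariant closed disk bundle $U$ whose fibers have area $1$, such that a neighborhood of $U$ embeds symplectically in $X$. The image of the zero section is homologous to $D$.
\end{lemma}

\begin{proof}
Blow up $X\times\CP^1$ along $D\times\{0\}$. The fiber over $0$ is the union of $X$ and the exceptional divisor $E$, which is the projective completion of $\cN$. They meet in the section at infinity of $E$. Pick a rational $s>1$ such that $c_1(X)-s[D]$ is ample. The class $c_1(X)-s[E]$ is ample on the copy of $X$ in each fiber. It is ample on $E$, since it has degree $s$ on the rulings and is ample on the zero section and the section at infinity. After adding a large class from $\CP^1$ it is ample on the blow-up.

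Choose a K\"ahler form in this class that is invariant under the circle action on $\CP^1$. That action rotates the fibers of $\cN$, with proper moment map $\cN\to[0,s)$. Let $U$ be the preimage of $[0,1]$. Symplectic parallel transport along a ray in $\CP^1$ embeds a neighborhood of $U$ in a smooth fiber. The image of the zero section is isotopic to the intersection of this fiber with the proper transform of $D\times\CP^1$. By Moser's theorem the fiber can be identified with $(X,\omega)$.
\end{proof}

We regard $U$ as a subset of $X$ and write $D$ for its zero section. Let $S=\partial U$. To distinguish it from the submanifold $D$, we denote the reduced space by $B=S/S^1$. It is the complex manifold $D$ with a K\"ahler form $\omega_B$.

The closed form $\omega-p^*\omega_B$ on $U$ pulls back to zero on $S$ and has integral $1$ on each fiber. Hence it represents the Thom class. Restricting to $D$ gives $[\omega_B]=c_1(X)|_D-h=c_1(B)$.

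Put $Y=B^-\times X$ and define $\Lambda\subset Y$ by \eqref{Lambda}. A \emph{fiber disk} is a disk of the form $\{x\}\times(U\cap p^{-1}(x))$. Its class $\beta_0$ has area $1$ and Maslov index $2$. Since $\pi_1(S)$ is generated by the fiber, $H_2(Y,\Lambda)$ is generated by $\beta_0$ and spheres. So $\Lambda$ is monotone. The bundle $T\Lambda\oplus TB\cong\R\oplus p^*(TB\oplus TB)$ has a canonical spin structure.

Let $\alpha$ be a connection form on $S$ with fiber integral $1$, so that $d\alpha=-p^*\sigma$ with $[\sigma]=h$. Fix $z_0=e^{\tau_0}$ and put
$$
\tau=\tau_0+t,\qquad z=e^\tau\in\cO .
$$
We give $X$ the zero $B$-field, $B$ the $B$-field $-\tau\sigma$, and $\Lambda$ the line bundle with holonomy $\exp(\tau\int\alpha)$. There are two integral classes $\kappa_X,\kappa_B\in H^2(Y,\Lambda)$, whose values on a disk $u=(u_B,u_X)$ are
$$
\kappa_X(u)=u_X\cdot D,\qquad \kappa_B(u)=\int u_B^*\sigma+\int_{\partial u}\alpha .
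$$
Their images in $H^2(Y)$ are $[D]$ and $h$, and both take the value $1$ on $\beta_0$. The weight of a disk is $z^{\kappa_B}$. Thus
$$
w(\Lambda)=W(z):=\sum\nolimits_\beta n_\beta z^{\kappa_B(\beta)},\qquad f_{\kappa_B}=zW'(z).
$$

Extend the complex structure of $\cN$ from a neighborhood of $U$ to a compatible almost complex structure on $X$. Let $J_0$ be its product with the conjugate complex structure on $B$.

\begin{lemma}[Disks that meet the divisor]\label{disks}
Let $u=(u_B,u_X)$ be a $J_0$-holomorphic sphere, or disk with boundary on $\Lambda$, of area $1$. If $u_X$ meets $D$ and is not contained in $D$, then $u$ is a fiber disk. Moreover $f_{\kappa_X}=\varsigma z$ for a sign $\varsigma$ that depends only on $n$.
\end{lemma}

\begin{proof}
The integral of the Thom form $\omega-p^*\omega_B$ over $u_X^{-1}(U)$ is $u_X\cdot D$. No transversality to $S$ is needed here: near $S$, the extension of this form by zero has a Lipschitz primitive that vanishes on $S$ and outside $U$. Therefore
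$$
\area(u)=u_X\cdot D+\int_{u_X^{-1}(U)}(p\circ u_X)^*\omega_B+\int_{u_X^{-1}(X\setminus U)}u_X^*\omega+\int u_B^*(-\omega_B).
$$
The first term is at least $1$ by positivity of intersections. The other three are areas of holomorphic maps, so they vanish. Hence $u_B$ is constant and $u_X$ has degree one onto a fiber of $U$.

Along a fiber disk, the tangent bundle pair is an extension of the constant pair $(T_xB^-\oplus T_xB,\Delta)$ by the tangent pair of the disk. So the fiber disks are regular, and exactly one passes through each point of $\Lambda$. Its sign $\varsigma$ is determined by this bundle pair and its spin structure, which up to deformation depend only on $n$. By Gromov compactness, for $J$ near $J_0$ the only $J$-holomorphic disks of area $1$ that meet $B\times D$ are the deformations of the fiber disks. This gives the formula for $f_{\kappa_X}$.
\end{proof}

We will see in Remark~\ref{sign} that $\varsigma=1$. This is used everywhere except in Section~\ref{sec:res}, where it is proven.

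\subsection{Reduction to exact triangles}\label{sec:red}

For $V\in\{B,X\}$ let $Q_V$ be the quantum cohomology of $V$ over $\cO$, with the $B$-fields chosen above. Define
$$
P_B=(\Lambda,\Lambda^t),\quad e_B=h-zW'(z)\in Q_B,\qquad
P_X=(\Lambda^t,\Lambda),\quad e_X=[D]-z\in Q_X .
$$

\begin{theorem}\label{triangles}
For $V=B$ and for $V=X$ there is an exact triangle
$$
\Delta_V\xrightarrow{\;e_V\;}\Delta_V\xrightarrow{\;\eta\;}P_V\longrightarrow\Delta_V[1]
$$
of twisted complexes over $\Fuk(V,V)_0$, with coefficients in $\cO$.
\end{theorem}

In the remainder of this section we deduce the results of the introduction from it.

\begin{definition}\label{defMF}
For a brane $L$ in $(B,-\tau\sigma)$ over $\cO$ put
$$
F_L=\lambda-W(z)-w(L)\in\cO .
$$
Let $\cT$ be the following $A_\infty$ category. An object is a pair $(L,E)$, where $F_L(0)=0$ and $E$ is a free $\Z_2$-graded $\cO$-module of finite rank with an odd endomorphism $\delta_E$ satisfying $\delta_E^2=\pm F_L$. The morphism complexes are $\hom(L,L')\otimes_\cO\Hom_\cO(E,E')$, with the tensor product operations. The sign of $\delta_E^2$ is fixed so as to cancel $\m_1^2$ in (Q1).

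The \emph{Koszul object} $\hat L=(L,E_L)$ is given by
$$
E_L=\cO v_0\oplus\cO v_1,\qquad \delta v_1=tv_0,\qquad \delta v_0=\pm (F_L/t)\,v_1 .
$$
We define $\MF(D,W-\lambda)_{z_0}$ as the full subcategory of $\cT$ on the Koszul objects, regarded as a category over $\C$.
\end{definition}

The factorization $E_L$ is the stabilized residue field, and we use it as in \cite{Dy}. Let $\Phi$ and $\Psi$ be the functors given by $\Lambda$ and $\Lambda^t$. If $K\in\Fuk(X)_\lambda$ and we extend scalars to $\cO$, then $F_{(K,\Lambda^t)}=0$. Taking $E=\cO$, we may regard $\Psi$ as a functor $\Fuk(X)_\lambda\to\cT$.

\begin{proof}[Proof of Theorem~\ref{general}]
\textbf{Step 1:} \emph{The functor $\Psi$ is cohomologically full and faithful on $\Fuk(X)_{\lambda,z_0}$, and vanishes on the complementary summand.}

Under the adjunction $\Hom_\cT(\Psi K,\Psi K')\cong\Hom_\cO(K,\Phi\Psi K')$, the map induced by $\Psi$ becomes composition with $\eta$. Evaluate the triangle for $V=X$ on $K'$. Multiplication by $[D]-z$ is injective on $\Hom(K,K')\otimes\cO$, so we obtain
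$$
\Hom_\cT(\Psi K,\Psi K')\cong\bigl(\Hom(K,K')\otimes\cO\bigr)\big/\bigl([D]-z_0e^t\bigr).
$$
The generalized $z_0$-eigenspace of $[D]$ in $\Hom(K,K')$ maps isomorphically onto this quotient. The other generalized eigenspaces map to zero.

\medskip\noindent
\textbf{Step 2:} \emph{Every Koszul object satisfies $\hat L\cong\Psi(\Phi_0L_0)$.}

Reducing modulo $t$ and taking the coefficient of $v_0$ defines a surjective chain map
\begin{equation}\label{koszul}
\hom_\cT(\Psi K,\hat L)\longrightarrow\hom(\Psi_0K,L_0),
\end{equation}
compatible with precomposition. Its kernel is the tensor product of $\hom(\Psi K,L)$ with the factorization $\cO\, tv_0\oplus\cO v_1$. This factorization is contractible, so \eqref{koszul} is a quasi-isomorphism. Let $c:\Psi\Phi_0L_0\to\hat L$ be the morphism that it takes to the counit $\eps:\Psi_0\Phi_0L_0\to L_0$. For every $K$ the composition
$$
\Hom(K,\Phi_0L_0)\xrightarrow{\Psi}\Hom_\cT(\Psi K,\Psi\Phi_0L_0)\xrightarrow{c}\Hom_\cT(\Psi K,\hat L)\cong\Hom(\Psi_0K,L_0)
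$$
is the adjunction isomorphism. The first arrow is surjective by Step~1, so both arrows are bijective. Hence $G=\Cone(c)$ satisfies $\Hom(\Psi K,G)=0$ for all $K$. Since the complexes are finite and free, also $\Hom(\Psi_0K,G_0)=0$.

By \eqref{acts}, the class $h$ acts on $L_0$ as $-\frac d{dt}|_0w(L)$. So $e_B$ acts as the scalar $F_L'(0)$. The triangle for $V=B$, reduced modulo $t$, identifies $\Psi_0\Phi_0L_0$ with the cone of this scalar on $L_0$. By definition $\hat L_0$ is the same cone. Thus $\Hom(\hat L_0,G_0)=0$, and Nakayama's lemma gives $\Hom(\hat L,G)=0$. Neither the source nor the target of $c$ has a nonzero morphism to $G$. Hence $\Hom(G,G)=0$ and $c$ is an isomorphism.

\medskip\noindent
\textbf{Step 3:} \emph{The Koszul objects split-generate each $\Psi K$.}

The Koszul object of $(K,\Lambda^t)$ is the cone of $t$ on $\Psi K$. By the octahedral axiom, it generates the cone of $t^k$ for each $k\geq 1$. By Step~1 the endomorphism $t^k$ of $\Psi K$ is zero for large $k$, and then its cone contains $\Psi K$ as a summand.

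\medskip
By Steps 2 and 3, the image of $\Psi$ and the Koszul objects split-generate the same subcategory. Step~1 identifies it with the split closure of the twisted complexes over $\Fuk(X)_{\lambda,z_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1:} \emph{We have $W(z)=z+az^{-d/r}$, where $a\in\Z$ vanishes unless $r=1$.}

Evaluating on $\beta_0$ and on spheres in each factor shows that on $H_2(Y,\Lambda)$
$$
d\cdot\area=N\kappa_X-r\kappa_B,\qquad \area\equiv\kappa_X\pmod r .
$$
By Lemma~\ref{disks}, the disks of area $1$ that meet $D$ contribute $z$ to $W$. All others have $\kappa_X=0$, which forces $r=1$ and $\kappa_B=-d$.

\medskip\noindent
\textbf{Step 2:} \emph{Choice of parameters.}

By \eqref{acts}, $[D]$ acts on each object of $\Fuk(X)_\lambda$ as $z_0:=d\lambda/N$. So $\Fuk(X)_{\lambda,z_0}$ is the whole category. Fix a logarithm $\tau_0$ of $z_0$. Equation \eqref{eigen} says that
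\begin{equation}\label{critical}
(\mu+a)e^{-d\tau_0/r}=r\lambda/N
\end{equation}
holds up to an $r$-th root of unity. We may assume that it holds exactly. Indeed, if $r>1$ then $a=0$, and we can add $2\pi i\,\omega/r$ to the $B$-field of every manifold in every brane. This multiplies disk invariants by $e^{2\pi i/r}$. By the rescaling in Step~3 below, it does not change the $\Z$-graded category on the left of \eqref{equiv}. On $D$ itself the new $B$-field is absorbed by a line bundle, since $c_1(D)/r$ is integral.

Choose $\alpha$ so that $\sigma=\frac dr\omega_B$, and put $s=-d\tau/r$. For $L\in\cA:=\Fuk(D)_\mu$, let $L^\tau$ be the brane over $\cO$ obtained by adding $s\omega$ to all $B$-fields. It is a brane in $(B,-\tau\sigma)$ with $w(L^\tau)=e^s\mu$. Thus
$$
F_{L^\tau}=F:=\lambda-e^\tau-(\mu+a)e^{-d\tau/r}
$$
is independent of $L$. From \eqref{critical} we compute
$$
F(0)=F'(0)=0,\qquad F''(0)=-d\lambda/r\neq0 .
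$$
Every brane in $(B,-\tau_0\sigma)$ with disk invariant $\lambda-W(z_0)$ is the reduction of some $L^\tau$. By Step~2 of the previous proof, a Koszul object depends only on the reduction of its brane. So $\MF(D,W-\lambda)_{z_0}$ is Morita equivalent to $\cA^\tau\otimes_\cO\End(E)$, where $\cA^\tau$ is the category of the branes $L^\tau$ and $E$ is the Koszul factorization of $F$.

\medskip\noindent
\textbf{Step 3:} \emph{Elimination of the variable $t$.}

Write $\delta_E^2=\phi^2$, with $\phi$ a generator of the maximal ideal of $\cO$. After rescaling the basis of $E$ we have $\delta_E=\phi\gamma$, where $\gamma$ is odd and $\gamma^2=1$. The algebra $\End(E)$ is the Clifford algebra over $\cO$ on $\gamma$ and a second odd generator $\theta$, with $\theta^2=1$ and $\theta\gamma=-\gamma\theta$. Its differential takes $\gamma$ to $2\phi$ and $\theta$ to $0$. Hence the inclusion of $\Cl_1=\C\oplus\C\theta$ in $\End(E)$ is a quasi-isomorphism of dg algebras over $\C$.

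In $\cA^\tau$ each polygon has the additional weight $e^{s\area}$, and the polygons counted by $\m_k$ have index $2-k$. Put $y=e^{s/2}\in\cO^\times$ and rescale each generator $x$ by $e^{-s\act(x)}$. By \eqref{areaindex}, $\cA^\tau$ becomes $\cA\otimes\cO$ with operations $y^{2-k}\m_k$. Multiplication by $y^l$ on morphisms of degree $l\in\Z$ therefore defines a strict $A_\infty$ functor
$$
(\cA\otimes\Cl_1\otimes\Cl_j)^\Z\longrightarrow(\cA^\tau\otimes_\cO\End(E)\otimes\Cl_j)^\Z .
$$
To see that it is a quasi-isomorphism, split each morphism complex of $\cA$ into its cohomology and a contractible complex, and use $\Cl_1\simeq\End(E)$. Together with Theorem~\ref{general} this gives \eqref{equiv}. The object $L$ corresponds to the Koszul object of $L^\tau$, hence to the lift $\tilde L:=\Phi_0(L^\tau_0)$.
\end{proof}

\begin{corollary}\label{generation}
In the situation of Theorem~\ref{main} there are isomorphisms
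$$
HF(\tilde L,\tilde L')\cong HF(L,L')\otimes\Cl_1
$$
compatible with products. Every object of $\Fuk(X)_\lambda$ is a direct summand of a lift. A collection of objects split-generates $\Fuk(D)_\mu$ if and only if its lifts split-generate $\Fuk(X)_\lambda$.
\end{corollary}

\begin{proof}
The first claim is \eqref{equiv} with $j=0$. At $t=0$, the classes $e_X$ and $e_B$ act as zero on all objects in question. So Theorem~\ref{triangles} gives $\Phi_0\Psi_0K\cong K\oplus K[1]$ and $\Psi_0\Phi_0L\cong L\oplus L[1]$. The other claims follow, since $\Phi_0$ and $\Psi_0$ preserve cones and summands.
\end{proof}

\section{Exact triangles for the two compositions}\label{sec:tri}

It remains to prove Theorem~\ref{triangles}. All coefficients are in $\cO$ unless indicated. The proof is algebraic once we know two facts, which are established in the subsections below.
\begin{itemize}
\item The element $e_V$ is not a zero divisor, and it generates the annihilator of $1_\Lambda\in HF(\Lambda,\Lambda)$ in $Q_V$ (Proposition~\ref{residue}).
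\item On $B$, every morphism to $P_B$ that is killed by $\eps$ factors through $\eta$ (Proposition~\ref{gysin}).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{triangles}]
We drop the subscript $V$ where possible. Let $C=\Cone(e)$, with its structure maps $\iota:\Delta\to C$ and $\pi:C\to\Delta$. Since $e$ is not a zero divisor, it is invertible over $\K$, and $\Hom(\Delta,C)=\iota Q\cong Q/e$.

By (Q3), both $\Hom(\Delta,P)$ and $\Hom(P,\Delta)$ are isomorphic to $HF(\Lambda,\Lambda)$. They are killed by $e$, so they have finite length $\ell$ over $\cO$, and $\ell$ does not depend on $V$. The annihilators of $\eta$ and $\eps$ are equal to $eQ$. As $e\eps=0$, we can choose $g:P\to C$ with $\pi g=\eps$.

\medskip\noindent
\textbf{Step 1:} \emph{There is $f:C\to P$ with $gf=1_C$.}

We tensor the morphism complexes with the injective module $\K/\cO$. By (Q4), the pairing
$$
\Hom(P,\Delta)\otimes\Hom(\Delta,P;\K/\cO)\to\K/\cO
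$$
is perfect. An element $q\in Q$ therefore pairs trivially with the image of
$$
\eps_*:\Hom(\Delta,P;\K/\cO)\to Q\otimes\K/\cO
$$
if and only if $q\eps=0$, that is, if and only if $q\in eQ$. By Matlis duality the image is the annihilator of $eQ$, which is the kernel of $e$ on $Q\otimes\K/\cO$.

On the other hand $e$ is surjective on $Q\otimes\K/\cO$. So $\pi_*$ identifies $\Hom(\Delta,C;\K/\cO)$ with the same kernel. It follows that $g_*$ is surjective with coefficients in $\K/\cO$. The complexes $\hom(\Delta,P)$ and $\hom(\Delta,C)$ are acyclic over $\K$, so their Bockstein maps are isomorphisms. Hence $g_*:\Hom(\Delta,P)\to\Hom(\Delta,C)$ is surjective over $\cO$.

Pick $\eta'$ with $g\eta'=\iota$. Since $\eta'e=0$, there is $f':C\to P$ with $f'\iota=\eta'$. Then $gf'$ induces the identity on $\Hom(\Delta,C)=\iota Q$. By the five lemma it induces a bijection on $\Hom(C,C)$, so it is invertible. We take $f=f'(gf')^{-1}$.

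\medskip\noindent
\textbf{Step 2:} \emph{For $V=B$, the morphism $g$ is an isomorphism.}

The map $\eps_*:\Hom(\Delta,P)\to Q$ vanishes, since its source is torsion and its target is free. By Proposition~\ref{gysin}, $\eta$ generates $\Hom(\Delta,P)$. So Step~1 gives $g\eta=\iota u$, with $u\in Q$ invertible modulo $e$.

Let $x=1_P-fg$. Then $gx=0$, hence $\eps x=0$. Proposition~\ref{gysin} gives $x=\eta y$ with $y\in\Hom(P,\Delta)$. Now $\iota uy=gx=0$, so $uy\in e\Hom(P,\Delta)=0$. Therefore $y=0$ and $fg=1_P$.

\medskip\noindent
\textbf{Step 3:} \emph{For $V=X$, the morphism $g$ is an isomorphism.}

For either $V$, the module $\Hom(P_V,C_V)$ has length $2\ell$, because $e_V$ acts as zero on $\Hom(P_V,\Delta_V)$. So $\Hom(P_B,P_B)$ has length $2\ell$ by Step~2. But $\Hom(P_B,P_B)$ and $\Hom(P_X,P_X)$ are both the Floer cohomology of the cyclic sequence $(\Lambda,\Lambda^t,\Lambda,\Lambda^t)$. Thus
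$$
g_*:\Hom(P_X,P_X)\to\Hom(P_X,C_X)
$$
is a map between modules of the same finite length. It is surjective by Step~1, hence injective. It kills $1_P-fg$, so $fg=1_P$.

\medskip
In both cases write $g\eta=\iota u$. The annihilator of $\eta$ is $eQ$, so multiplication by $u$ is injective on $Q/e$, and hence bijective. Since $Q$ is a finite product of local rings, we can change $u$ modulo $e$ to an even unit of $Q$. This unit commutes with $e$. Therefore the pair of morphisms $(e,\eta)$ is isomorphic to the pair $(e,\iota)$.
\end{proof}

\begin{remark}
Applying $\Hom(\Delta_V,\cdot)$ gives ring isomorphisms
$$
Q_X/e_X\cong HF(\Lambda,\Lambda)\cong Q_B/e_B .
$$
This is the closed string counterpart of Theorem~\ref{general}. For ample $D$, compare the quantum Lefschetz statements in \cite{GLLX}.
\end{remark}

\subsection{Residue formula}\label{sec:res}

In this subsection we put $e_X=[D]-\varsigma z$, with the sign from Lemma~\ref{disks}. Then for both $V$ we have $e_V=\bar\kappa_V-f_{\kappa_V}$, where $\bar\kappa_V\in H^2(V)$ is the image of $\kappa_V$.

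\begin{proposition}\label{residue}
For $V\in\{B,X\}$, the element $e_V$ is not a zero divisor in $Q_V$. The kernel of the map $Q_V\to HF(\Lambda,\Lambda)$, $q\mapsto q\cdot1_\Lambda$, is $e_VQ_V$.
\end{proposition}

After folding, this is a statement about the ordinary Floer cohomology of $\Lambda\subset Y$. The map is the restriction of the closed-open map to the subring $Q_V$ of $QH(Y)=Q_B\otimes Q_X$. (The background class $w_2(B)$ cancels the signs that arise from conjugating $B$.) We may therefore use almost complex structures on $Y$ that are not split. We first fix chain level data. Let $m=2n-1$ be the dimension of $\Lambda$, and let
$$
\Theta=\{(p(x),x)\,|\,x\in U\},\qquad\partial\Theta=\Lambda .
$$

Represent $\kappa_V$ by a closed submanifold $Z\subset Y\setminus\Lambda$, taking $Z=B\times D$ if $V=X$. Choose a homogeneous basis $q_i$ of $H^*(V;\C)$ that is dual to generic smooth maps of closed oriented manifolds into $V$. Let $A_i$ be their products with the other factor of $Y$, and let $c_i=\deg q_i$ be their codimensions. Then $c_i\le m-1$, with one exception: for $V=X$ there is the cycle $B\times\{x_*\}$ of codimension $m+1$. We choose $x_*\notin U$, so that this cycle is disjoint from $\Theta$.

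Pick a generic $J$ close to $J_0$. The product $q_i\star\bar\kappa_V$ is represented by an $\cO$-linear combination $A_i\star Z$ of pseudocycles. It consists of the intersection $A_i\cap Z$ and of the cycles swept out by nonconstant $J$-holomorphic spheres that meet $A_i$ and $Z$; see \cite{MS} and \cite[Section~2]{Sh}.

Define $CF(\Lambda,\Lambda)$ using a small Hamiltonian that extends a Morse function on $\Lambda$, and generic almost complex structures close to $J$. On all surfaces below, the almost complex structure equals $J$ along the boundary and at the fixed interior marked point. The generators $x$ are the critical points, with degrees $0\le|x|\le m$. Solutions have classes in $H_2(Y,\Lambda)$, so their areas are integers. For small Hamiltonian terms these areas are nonnegative, and the solutions of area zero lie in any given neighborhood of $\Lambda$.

For a pseudochain $A$ of codimension $c$, let $\psi(A)\in CF(\Lambda,\Lambda)$ count disks with one output $x$ whose center maps to $A$. The rigid ones satisfy
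\begin{equation}\label{dim}
|x|+2\area=c .
\end{equation}
We have $\partial\psi(A)=\pm\psi(\partial A)$, and $\psi$ induces the closed-open map. For $q=\sum\lambda_iq_i$ we put $\psi(q)=\sum\lambda_i\psi(A_i)$. Finally, let $\tr:CF(\Lambda,\Lambda)\to\cO$ count disks with one input. It is a chain map. The rigid disks satisfy $m-|x|+2\area=0$, so they have area zero, and $\tr$ vanishes on generators of degree less than $m$.

\begin{proof}[Proof of Proposition~\ref{residue}]
\textbf{Step 1:} \emph{There are cochains $G_i$ with}
\begin{equation}\label{homotopy}
\psi(A_i\star Z)-f_{\kappa_V}\psi(A_i)=\pm\partial G_i .
\end{equation}

On the disks that define $\psi(A_i)$, put the output at $1$ and add a marked point that moves in the interval $(-1,0)$ and maps to $Z$. The perturbation data do not depend on this point. Let $G_i$ count the rigid configurations. These satisfy
\begin{equation}\label{dimG}
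|x|+2\area=c_i+1 .
\end{equation}

The one-dimensional moduli spaces have three kinds of ends. Breaking at the output gives $\partial G_i$. Collision of the two marked points gives $\psi(A_i\star Z)$. In the third kind, the moving point tends to $-1$. Since $Z$ is disjoint from $\Lambda$, that point must then lie on a nonconstant bubble. By the dimension formula, this is a disk of Maslov index two attached at $-1$ to one of the disks counted by $\psi(A_i)$. The weighted number of Maslov index two disks through a given point of $\Lambda$, with an interior point on $Z$, is $f_{\kappa_V}$. Any other disk bubble leaves a component of negative expected dimension, and the remaining sphere bubbles have codimension at least two. This proves \eqref{homotopy}.

For $A_i=Y$ we recover \eqref{divisor}, so $e_V\cdot1_\Lambda=0$. Since $z$ is not algebraic over $\C$, the element $e_X$ is invertible over $\K$. Hence $CF(\Lambda,\Lambda)\otimes\K$ is acyclic. For either $V$ we can thus define a $\K$-linear functional
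$$
\varrho:Q_V\otimes\K\to\K,\qquad\varrho(q)=\tr(\xi)\quad\text{for any $\xi$ with }\partial\xi=\psi(q).
$$
If $q\in Q_V$ annihilates $1_\Lambda$, then $\xi$ can be chosen over $\cO$, and so $\varrho(q)\in\cO$.

\medskip\noindent
\textbf{Step 2:} \emph{We have $\tr G_i=0$. The only term of $A_i\star Z$ that can have codimension greater than $m$ is $A_i\cap Z$ with $c_i=m-1$.}

By \eqref{dimG}, a disk contributing to $\tr G_i$ has either area zero, or area one with $A_i=B\times\{x_*\}$. Disks of area zero stay near $\Lambda$ and so miss $Z$.

Suppose that disks of the second type exist for a sequence of data converging to $J_0$ and to the zero Hamiltonian. Both marked points stay at positive distance from $\Lambda$, so in the Gromov limit each lies on a nonconstant component. As the total area is one, there is only one such component. It meets $B\times D$ and $B\times\{x_*\}$. This contradicts Lemma~\ref{disks}, because $x_*\notin U$. So $\tr G_i=0$ if the data are close enough to the limit.

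Spheres of area $k\ge1$ contribute to $A_i\star Z$ in codimension $c_i+2-2k$. This exceeds $m$ only for $k=1$ and $A_i=B\times\{x_*\}$, and the same compactness argument excludes such spheres. For this $A_i$ the intersection $A_i\cap Z$ is empty as well.

\medskip\noindent
\textbf{Step 3:} \emph{For all $q\in Q_V\otimes\K$ we have the residue formula}
\begin{equation}\label{res}
\varrho(q\star e_V)=\pm\int_Dq|_D ,
\end{equation}
\emph{where for $V=B$ we identify $B$ with $D$.}

It suffices to take $q=q_i$. Write $q_i\star\bar\kappa_V=\sum_j\lambda_jq_j$. Bordism of pseudocycles is homology \cite{Zi}, so there is an $\cO$-linear combination $\Sigma$ of bordisms with
$$
\partial\Sigma=A_i\star Z-\sum\nolimits_j\lambda_jA_j .
$$
We choose $\Sigma$ after $J$ and before the Floer perturbation data. By \eqref{homotopy}, the cochain $\pm\psi(\Sigma)\pm G_i$ is a primitive of $\psi(q_i\star e_V)$. So Step~2 gives $\varrho(q_i\star e_V)=\pm\tr\psi(\Sigma)$.

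The components of $\Sigma$ have codimension at most $m$. By \eqref{dim}, only the part $\Sigma'$ of codimension $m$ contributes to the trace, and it does so through disks of area zero. By Step~2, its boundary is $A_i\cap Z$ (if $c_i=m-1$), plus a multiple of $B\times\{x_*\}$ (if $V=X$). Both are compact and disjoint from $\Lambda$.

Glue the surfaces that define $\psi$ and $\tr$ to a closed disk, and then turn off the Hamiltonian term. Throughout this deformation, the solutions of area zero stay near $\Lambda$. They have weight $1$, they do not bubble, and their centers never reach $\partial\Sigma'$. So the number with center on $\Sigma'$ does not change. At the end the solutions are the constant disks, which are regular. Therefore
$$
\tr\psi(\Sigma)=\pm\,\Sigma'\cdot\Lambda=\pm\,\partial\Sigma'\cdot\Theta .
$$
Since $B\times\{x_*\}$ is disjoint from $\Theta$, this vanishes unless $c_i=m-1$. In that case it equals $\pm(A_i\cap Z)\cdot\Theta$, with a sign independent of $i$. Now $\kappa_V(\beta_0)=1$, so $\kappa_V$ restricts to the Thom class of $(\Theta,\Lambda)\cong(U,S)$. Hence $(A_i\cap Z)\cdot\Theta=\int_Dq_i|_D$, which proves \eqref{res}.

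\medskip\noindent
\textbf{Step 4:} \emph{Conclusion.}

The right hand side of \eqref{res} is $\pm\int_Vq\star\nu_V$, where $\nu_B=1$ and $\nu_X=[D]$. If $q\star e_B=0$, then \eqref{res} gives $\int_Bq'\star q=0$ for all $q'$, so $q=0$. Thus $e_B$, like $e_X$, is invertible over $\K$.

Suppose now that $q\in Q_V$ annihilates $1_\Lambda$. Then so does $q'\star q$ for every $q'\in Q_V$, and hence
$$
\int_Vq'\star q\star e_V^{-1}\star\nu_V=\pm\varrho(q'\star q)\in\cO .
$$
The Poincar\'e pairing is perfect over $\cO$, so $q\star\nu_V\in e_VQ_V$. Finally, $\nu_V$ is invertible modulo $e_V$, since $\nu_X\equiv\varsigma z$. Therefore $q\in e_VQ_V$.
\end{proof}

\begin{remark}\label{sign}
We can now determine $\varsigma$. It depends only on $n$, so it is enough to consider a hyperplane in $\CP^n$. Here $r=n\geq2$, and the congruence in Step~1 of the proof of Theorem~\ref{main} gives $W(z)=\varsigma z$. Take $z_0=\varsigma$. The hyperplane class of $\CP^n$ has the eigenvalue $1$, so $e_X$ is not invertible. Hence $1_\Lambda\ne0$ by Proposition~\ref{residue}, and $e_B=h-\varsigma z$ is not invertible either. Thus $h$ has the eigenvalue $1$ at $t=0$. But $h^n=z^{-1}$ in $Q_B$, so $\varsigma=z_0=1$.
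\end{remark}

\subsection{Action filtration}\label{sec:gysin}

The last ingredient is the part of the Gysin sequence that is detected by solutions of small energy. The method is that of \cite{Se,Pe}. We give the proof because the statements there do not cover our coefficients and test objects.

\begin{proposition}\label{gysin}
For every $K\in\Fuk(B,B)_0$ the sequence
$$
\Hom(K,\Delta_B)\xrightarrow{\;\eta_*\;}\Hom(K,P_B)\xrightarrow{\;\eps_*\;}\Hom(K,\Delta_B)
$$
is exact in the middle.
\end{proposition}

\begin{proof}
The complex $CF_1=\hom(K,\Delta_B)$ belongs to a cyclic sequence with a distinguished strip labeled $B$. The complex $CF_2=\hom(K,P_B)$ is obtained by inserting into that strip a strip labeled $X$, with both seams on $\Lambda$. The map $\eta_*$ is induced by a chain map $I:CF_1\to CF_2$. It counts quilts whose $X$-patch is a half-strip, rounded off on one side and outgoing on the other. Likewise, $\eps_*$ is induced by a chain map $\Pi:CF_2\to CF_1$ for which the half-strip is incoming.

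\medskip\noindent
\textbf{Step 1:} \emph{Choice of generators.}

Move the terms of $K$ by generic Hamiltonian isotopies, so that $CF_1$ is defined without Hamiltonian term, by a finite transverse intersection $\cI$ and regular almost complex structures \cite{WWc}. The areas of strips from $x\in\cI$ to $y\in\cI$ lie in a single coset of $\Z$. We may assume that this coset differs from $\Z$ when $x\ne y$. Indeed, this is an open condition, and it is achieved by small Hamiltonians that are constant near each component of each point of $\cI$.

The intersection underlying $CF_2$ is clean. For each $x\in\cI$ it consists of one circle, namely the fiber of $S$ over the $B$-component of $x$. Choose $\chi:X\to[0,1]$ whose restriction to each of these circles has exactly two critical points, both nondegenerate, with values $0$ and $1$. These are also critical points of $\chi$ on $X$. On the new strip we use the Hamiltonian $\delta\chi$. For small $\delta>0$, the generators of $CF_2$ over $x$ are two constant chords $x'$ and $x''$, with $\chi(x')=0$ and $\chi(x'')=1$. An arc of the circle gives a strip from $x'$ to $x''$ of area zero and index $\pm1$.

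On all surfaces below, the area of a quilt from a generator over $x$ to a generator over $y$ lies in the coset attached to $(x,y)$. For solutions, area and energy differ by $O(\delta)$. So for small $\delta$ all solutions have nonnegative area, and area zero forces $x=y$.

\medskip\noindent
\textbf{Step 2:} \emph{The terms of area zero are $I(x)=\pm x'$, $\Pi(x')=0$ and $\Pi(x'')=\pm x$.}

Use the Hamiltonian term $\delta\rho(s)\chi$ on the end of the $X$-patch, where $s$ is the coordinate along the end. For $I$, the cutoff function $\rho$ increases from $0$ to $1$; for $\Pi$ it decreases from $1$ to $0$. We fix the sign of Hamiltonian vector fields so that the energy is $E(u)=\area(u)+\delta\int\rho\,\partial_s(\chi\circ u)$. Integration by parts gives
$$
E(u)=\area(u)-\delta\int|\rho'|\,\chi(u),\qquad
E(u)=\area(u)-\delta\int|\rho'|\,(1-\chi(u))
$$
for a solution from $x$ to $x'$ in the first case, and from $x''$ to $x$ in the second. In each case the constant map is thus the only solution of area zero.

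The same identities hold for the linearized equations at these constants, with $\chi$ and $1-\chi$ replaced by their quadratic parts, which are nonnegative. So the linearized operators are injective, and their indices $i_1,i_2$ are at most zero.

Now glue the first constant, the arc from $x'$ to $x''$, and the second constant. The domain is the quilted cylinder of $CF_1$ with a disk labeled $X$ inserted in the $B$-strip, and the map is homotopic to a constant. This domain is an interior connected sum with a sphere made of two patches. A constant map on that sphere has index $\dim\Lambda$. So the glued map has index
\begin{equation}\label{indexone}
\dim\Lambda-\dim B=1 .
\end{equation}
Hence $i_1+i_2\pm1=1$. It follows that $i_1=i_2=0$ and that the arc has index $+1$. Both constants are therefore regular and rigid. Quilts of area zero from $x$ to $x''$, or from $x'$ to $x$, have index $1$ and are not counted.

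To make the other moduli spaces regular we add a generic perturbation, small compared to $\delta$, and keep labeling homotopy classes by their previous areas. By compactness and the implicit function theorem, the counts just made do not change.

\medskip\noindent
\textbf{Step 3:} \emph{The composition $\Pi I$ has a null-homotopy whose terms have nonnegative area.}

Consider the cylinder with an inserted disk, with no Hamiltonian term, and with the almost complex structure of $CF_1$ outside a small neighborhood of the disk. We claim that there are no solutions of index zero once the disk is small enough.

Otherwise, shrink the disk to a point along a sequence of such solutions from $x$ to $y$. Their areas are fixed by the area-index relation. A subsequence converges, away from finitely many points, to a broken Floer trajectory of $CF_1$ from $x$ to $y$, and the singularities are removable. The area of the limit is at most that of the sequence. By \eqref{indexone} and the area-index relation, a map on the cylinder with a disk has index one more than a map on the plain cylinder with the same area and limits. So the limit has total index at most $-1$, which contradicts regularity.

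Fix such a small disk before choosing $\delta$. Deform the surface obtained by gluing those of $I$ and $\Pi$ to this one, turning off the Hamiltonian term on the way. The parametrized count is a null-homotopy $T$ of $\Pi I$. Area and energy differ by $O(\delta)$ along the deformation, so the terms of $T$ have nonnegative area. They have index $-1$. By \eqref{indexone}, none of them has area zero.

\medskip\noindent
\textbf{Step 4:} \emph{The total complex of $CF_1\to CF_2\to CF_1$ is acyclic.}

Its differential is built from the Floer differentials and from $I$, $\Pi$ and $T$. By the area-index relation and additivity under gluing, there is a real function $\act$ on its generators such that every term from $x$ to $y$ has area $\frac12+\act(x)-\act(y)$. Pass to the two-periodic $\Z$-graded complex, and give the copy of $x$ in degree $l$ the level $\act(x)-l/2$. Each term of the differential lowers the level by its area. We obtain a filtration that is finite in each degree, and the associated graded complex retains only the terms of area zero.

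By Steps 2 and 3, the associated graded complex is the sum over $x\in\cI$ of the total complexes of the short exact sequences
$$
0\to\cO x\to\cO x'\oplus\cO x''\to\cO x\to0 .
$$
It is acyclic, and hence so is the total complex. Equivalently, $(\Pi,T):\Cone(I)\to CF_1$ is a quasi-isomorphism. The long exact sequence of $\Cone(I)$ now gives $\ker\eps_*=\operatorname{im}\eta_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} P.~Biran, \emph{Lagrangian non-intersections}, Geom. Funct. Anal. 16 (2006).

\bibitem{BC} P.~Biran and K.~Cieliebak, \emph{Symplectic topology on subcritical manifolds}, Comment. Math. Helv. 76 (2001).

\bibitem{BK} P.~Biran and M.~Khanevsky, \emph{A Floer--Gysin exact sequence for Lagrangian submanifolds}, Comment. Math. Helv. 88 (2013).

\bibitem{CHL} C.-H.~Cho, H.~Hong and S.-C.~Lau, \emph{Localized mirror functor constructed from a Lagrangian torus}, J. Geom. Phys. 136 (2019).

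\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).

\bibitem{Dy} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem{Fu} K.~Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, SIGMA 21 (2025).

\bibitem{GLLX} S.~Galkin, N.~C.~Leung, C.~Li and R.~Xiong, \emph{A-D-E diagrams, Hodge--Tate hyperplane sections and semisimple quantum cohomology}, with an appendix by P.~Belmans and M.~Reineke, arXiv:2509.01101.

\bibitem{JK} H.~Jo and J.~Kang, \emph{Biran decomposition and relative symplectic cohomology}, arXiv:2610.01334.

\bibitem{Ka} Y.~Kawamoto, \emph{Donaldson divisors and spectral invariants}, arXiv:2405.03444.

\bibitem{Kn} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

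\bibitem{MW} C.~Y.~Mak and W.~Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. 154 (2018).

\bibitem{MWW} S.~Ma'u, K.~Wehrheim and C.~Woodward, \emph{$A_\infty$ functors for Lagrangian correspondences}, Selecta Math. 24 (2018).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, AMS Colloquium Publications 52.

\bibitem{Oh} Y.-G.~Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993); Addendum, 48 (1995).

\bibitem{open} \emph{An open-string quantum Lefschetz formula: monotone case}, arXiv:2612.15246.

\bibitem{Pe} T.~Perutz, \emph{A symplectic Gysin sequence}, arXiv:0807.1863.

\bibitem{Se} P.~Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem{Sh} N.~Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).

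\bibitem{Sm} J.~Smith, \emph{Quantum cohomology and Fukaya summands from monotone Lagrangian tori}, preprint, 2024.

\bibitem{WW} K.~Wehrheim and C.~Woodward, \emph{Floer cohomology and geometric composition of Lagrangian correspondences}, Adv. Math. 230 (2012).

\bibitem{WWf} K.~Wehrheim and C.~Woodward, \emph{Functoriality for Lagrangian correspondences in Floer theory}, Quantum Topol. 1 (2010).

\bibitem{WWc} K.~Wehrheim and C.~Woodward, \emph{Quilted Floer trajectories with constant components}, Geom. Topol. 16 (2012).

\bibitem{WWq} K.~Wehrheim and C.~Woodward, \emph{Pseudoholomorphic quilts}, J. Symplectic Geom. 13 (2015).

\bibitem{WWo} K.~Wehrheim and C.~Woodward, \emph{Orientations for pseudoholomorphic quilts}, arXiv:1503.07803.

\bibitem{WWt} K.~Wehrheim and C.~Woodward, \emph{Floer field theory for tangles}, preprint, 2015.

\bibitem{WWtri} K.~Wehrheim and C.~Woodward, \emph{Exact triangle for fibered Dehn twists}, Res. Math. Sci. 3 (2016).

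\bibitem{Zi} A.~Zinger, \emph{Pseudocycles and integral homology}, Trans. Amer. Math. Soc. 360 (2008).

\end{thebibliography}

\end{document}
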